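\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\title{Space-time harmonic functions of polynomial growth on manifolds with time-dependent metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the analogue of Yau's finite-dimensionality conjecture for every complete ancient Ricci flow, with no assumption on curvature, volume or entropy. The space of solutions of the heat equation that grow with degree at most $k$ has dimension at most that of the corresponding Euclidean space of degree $Ck$. The constant $C$ is universal: it does not even depend on the dimension of the manifold. Under super Ricci flow these spaces are still finite-dimensional, but their dimension can grow faster than any power of $k$.

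The main tool is a bound of Weyl type for the singular values of the transition operator of Brownian motion under backwards Ricci flow.
\end{abstract}

\section{Brownian motion and space-time harmonic functions}

Let $M$ be a connected $n$-dimensional manifold and $(g(t))_{t \ge 0}$ a smooth family of complete Riemannian metrics on $M$, with distances $d_t$ and volume measures $\vol_t$. We put
\[
\cS := \frac{\partial g}{\partial t}, \qquad S := \tr_{g(t)} \cS, \qquad \cL := \frac{\partial}{\partial t} + \frac12 \Delta_{g(t)} .
\]
Throughout the paper $g$ is a backwards super Ricci flow:
\begin{equation}\label{super}
\cS \le \Ric .
\end{equation}
Kuwada and Philipowski~\cite[Theorem~1]{KP} showed that the diffusion $X$ generated by $\frac12\Delta_{g(t)}$ then has infinite lifetime. For $t<s$ let $\nu_{x,t;s}$ be the law of $X_s$ given $X_t = x$, let $p(x,t;\cdot,s)$ be its smooth positive density with respect to $\vol_s$, and let $P_{t,s}\varphi(x) := \int \varphi \, d\nu_{x,t;s}$. We fix a point $o \in M$, write $E$ for expectation given $X_0 = o$, and set $\nu_s := \nu_{o,0;s}$.

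For $k \ge 0$ we consider the vector space
\[
\cH_k := \Big\{ u \in C^\infty([0,\infty) \times M) \ \Big|\ \cL u = 0, \ \ \sup_{t \ge 0} \, (1+t)^{-k} E\big[u(t,X_t)^2\big] < \infty \Big\}.
\]
After reversing time, its elements are ancient solutions of the heat equation along an ancient flow. On Euclidean space $\cH_k$ consists of the heat polynomials of degree at most $k$, so that $\dim \cH_k(\R^n) = \binom{n+k}{n}$ for integer $k$.

We will use M\"uller's condition~\cite{mueller}. In our normalisation it says that
\begin{equation}\label{mueller}
\cD(v) := -\cL S - |\cS|^2 + (2 \dv \cS - dS)(v) + (\Ric - \cS)(v,v) \ge 0 \quad \text{for all } v \in TM .
\end{equation}
It implies \eqref{super}. Backwards Ricci flow $\cS = \Ric$ has $\cD = 0$. For a fixed metric, \eqref{mueller} means $\Ric \ge 0$.

\section{Main result}

\begin{theorem}\label{main}
There is a universal integer $C$ with the following property. If $g$ evolves under backwards Ricci flow, or more generally satisfies \eqref{mueller}, then for every integer $k \ge 1$
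\[
\dim \cH_k \ \le\ \binom{n+Ck}{n} = \dim \cH_{Ck}(\R^n).
\]
\end{theorem}

\begin{remark}\hfill
\begin{enumerate}
\item The flow may be collapsed and may have unbounded curvature. Euclidean space shows that the dependence on both $k$ and $n$ is optimal, apart from the value of $C$. We do not determine the best $C$.
\item Pointwise polynomial growth is covered. By Lemma~\ref{variance} there are points $z_t$ with $E[d_t(z_t,X_t)^2] \le 3nt$. By \eqref{twoset}, every solution with $|u(t,x)| \le A(1+\sqrt t + d_t(z_t,x))^k$ lies in $\cH_k$. For a fixed metric with $\Ric \ge 0$ one can take $z_t = o$.
\item Section~\ref{general} treats flows that satisfy only \eqref{super}, and gives applications to Ricci solitons.
\end{enumerate}
\end{remark}

Theorem~\ref{main} rests on an estimate for the contraction $P_{t,s} \colon L^2(\nu_s) \to L^2(\nu_t)$. We denote its singular values by $\sigma_j(P_{t,s}) := \inf\{ \|P_{t,s} - F\| \mid \operatorname{rank} F < j\}$.

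\begin{theorem}\label{weyl}
There is a universal constant $C_0 \ge 1$ such that, under \eqref{mueller}, for all $t>0$ and $\delta \in (0,1]$,
\[
\sigma_j\big(P_{t,(1+\delta)t}\big) \le e^{-n} \qquad \text{whenever } j \ge (C_0/\delta)^n .
\]
\end{theorem}

\begin{remark}\hfill
\begin{enumerate}
\item On $\R^n$ a Hermite polynomial of degree $l$ has singular value $(1+\delta)^{-l/2}$. Hence Theorem~\ref{weyl} is optimal apart from the value of $C_0$.
\item Theorem~\ref{weyl} also bounds the higher eigenvalues of the measures $\nu_s$. Let $\lambda \ge 1$, and suppose that $\int |\nabla \varphi|^2 d\nu_s \le (\lambda/s) \int \varphi^2 d\nu_s$ on a subspace of $C_c^\infty(M)$. Put $\delta = 1/(2\lambda)$ and $t = s/(1+\delta)$. By \eqref{poincare} below, $\|P_{t,s}\varphi\|^2 \ge \frac12 \|\varphi\|^2$ on this subspace. Its dimension is therefore at most $(2C_0\lambda)^n$.
\end{enumerate}
\end{remark}

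\section{Remarks concerning related work}\label{related}

Yau conjectured that harmonic functions of growth at most $k$ on a complete manifold with $\Ric \ge 0$ form a finite-dimensional space. Colding and Minicozzi~\cite{CM1,CM2} proved this, with the bound $C(n)k^{n-1}$; see also Li~\cite{li}. Ancient solutions of the heat equation for a fixed metric were counted by Lin and Zhang~\cite{linzhang}, and the bound $C(n)k^n$ of optimal order is due to Colding and Minicozzi~\cite{CM3}. The exact Euclidean bound for harmonic functions, which Yau had also asked about, has recently been disproved~\cite{openai}. These upper bounds come from volume comparison and a mean value inequality for a fixed metric, and their constants depend on $n$.

For evolving metrics, Liouville theorems were obtained by Guo, Philipowski and Thalmaier~\cite{GPT} and by Kunikawa and Sakurai~\cite{KS}. On a shrinking soliton the counting problem reduces to the spectrum of the drift Laplacian, which is discrete~\cite{HN,chengzhou}. Comparisons of such spectra with the Gaussian one were proposed by Milman~\cite{milman}. Ordinary harmonic functions on shrinking solitons are a different problem; see~\cite{maiou}. We know of no earlier dimension estimate for general ancient Ricci flows. Nor have we found the dimension-free form of Theorem~\ref{main} in the literature for a fixed metric.

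Our proof owes much to the study of conjugate heat kernels by Hein and Naber~\cite{HN} and Bamler~\cite{bamler}. Lemma~\ref{variance}, the hypercontractive estimate \eqref{hyper} and the variance bound in Lemma~\ref{entropy} appear in~\cite{bamler} for compact flows. Lemma~\ref{small} plays the part of Bamler's heat kernel and volume bounds. It is weaker than a pointwise bound, but it needs no curvature assumption and its dependence on $n$ is explicit.

For compact Ricci flows, Proposition~\ref{fisher} goes back to Perelman~\cite{perelman}. Huang and Peng~\cite{HP1,HP2} have recently established entropy monotonicity and pseudolocality for complete Ricci flows without curvature bounds. We include a direct proof of the inequality we need. It uses a Bochner formula dual to Lott's $\mathcal L_0$-transport~\cite{lott} (see also Flaim and Hupp~\cite{FH}), localised as in Chen~\cite{chen}. The determinant argument in Section~\ref{counting} is that of~\cite{CM1,li}. The use of Harnack inequalities to bound $L^2$-norms of heat kernels, as in Proposition~\ref{hs}, comes from the work of Wang~\cite{wang}.

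\section{Proof of Theorem~\ref{weyl}: Singular values of the transition operator}\label{singular}

The first part of this section uses only \eqref{super}. We start from two inequalities proved under this hypothesis, without further curvature assumptions, by Cheng~\cite{cheng}. Let $t<s$, $\tau = s-t$ and $\nu = \nu_{x,t;s}$. Then
\begin{align}
\Ent_\nu(\varphi^2) &\le 2\tau \int |\nabla \varphi|^2 \, d\nu , \label{lsi}\\
(P_{t,s}\varphi(x))^2 &\le e^{d_t(x,y)^2/\tau} \, P_{t,s}(\varphi^2)(y). \label{harnack}
\end{align}
In \eqref{harnack}, $\varphi$ is bounded and measurable. Since $g(s)$ is complete, \eqref{lsi} extends from test functions to all bounded locally Lipschitz $\varphi$. The standard consequences of \eqref{lsi} (see~\cite{BGL,AMS}) are
\begin{align}
\Var_\nu(\varphi) &\le \tau \int |\nabla\varphi|^2 \, d\nu, \label{poincare}\\
\nu(A)\,\nu(B) &\le \exp\big( - d_s(A,B)^2 / (4\tau) \big), \label{twoset}\\
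\int e^{\theta \psi^2} d\nu &\le \exp\Big( \frac{\theta}{1-2\theta\tau} \int \psi^2 \, d\nu \Big) \label{square}
\end{align}
for Borel sets $A,B$, for $1$-Lipschitz $\psi$ and for $0<\theta<1/(2\tau)$.

We also have, for $0<t<s$,
\begin{equation}\label{hyper}
\|P_{t,s}\varphi\|_{L^{1+s/t}(\nu_t)} \le \|\varphi\|_{L^2(\nu_s)} .
\end{equation}
It suffices to check this for smooth $\varphi>0$ that is constant outside a compact set. Put $u = P_{r,s}\varphi$ and $q(r) = 1+s/r$. By It\^o's formula,
\[
\frac{d}{dr} \log \|u\|_{L^{q}(\nu_r)} = \Big( \int u^q d\nu_r \Big)^{-1} \Big( \frac{q'}{q^2} \Ent_{\nu_r}(u^q) + \frac{q-1}{2} \int u^{q-2} |\nabla u|^2 d\nu_r \Big).
\]
This is nonnegative by \eqref{lsi}, because $rq' = -(q-1)$.

\begin{lemma}\label{variance}
For every $t>0$ we have $\iint d_t(x,y)^2 \, \nu_t(dx)\,\nu_t(dy) \le 3nt$.
\end{lemma}

\begin{proof}
Let $\gamma \colon [0,\ell] \to M$ be a minimizing unit-speed $g(r)$-geodesic from $x$ to $y \ne x$, with parallel orthonormal normal fields $e_i$. Apply the second variation formula to the fields $\cos(\pi a/2\ell)\,e_i(a)$ at $x$ and $\sin(\pi a/2\ell)\,e_i(a)$ at $y$. In the sense of upper barriers this gives
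\[
(\Delta_x + \Delta_y) d_r \le \frac{(n-1)\pi^2}{4\ell} - \int_\gamma \Ric(\dot\gamma,\dot\gamma), \qquad \partial_r d_r \le \frac12 \int_\gamma \Ric(\dot\gamma,\dot\gamma).
\]
Hence $(\partial_r + \frac12\Delta_x + \frac12\Delta_y) d_r^2 \le (n-1)\pi^2/4 + 2 \le 3n$. On the diagonal the left-hand side equals $2n$.

Let $X, X'$ be independent Brownian motions starting at $o$. Let $\kappa$ be the minimum of $t$ and their exit time from a smooth relatively compact domain in $M \times M$. Comparison with the solution of the Dirichlet problem gives $E[d_\kappa(X_\kappa,X'_\kappa)^2] \le 3nt$. Now exhaust $M \times M$, and use non-explosion and Fatou's lemma.
\end{proof}

The next lemma says that a set which is reached with some probability from one point is also reached, with comparable logarithmic probability, from almost all intermediate positions.

\begin{lemma}\label{spread}
Let $t<r<s$ with $r-t \le s-r$, and let $a,b \ge 0$. If $\nu_{x,t;s}(A) \ge e^{-a}$, then
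\[
\nu_{x,t;r}\big( \{ y \mid \nu_{y,r;s}(A) < e^{-(6a+4b+5)} \} \big) \le e^{-b}.
\]
\end{lemma}

\begin{proof}
Put $u = P_{r,s}1_A$, $\nu = \nu_{x,t;r}$ and $c = 6a+4b+5$. The set $U := \{u \ge e^{-a}/2\}$ has $\nu(U) \ge e^{-a}/2$, because $u \le 1$ and $\int u \, d\nu \ge e^{-a}$. Let $U' := \{u<e^{-c}\}$. By \eqref{harnack},
\[
d_r(U,U')^2 \ge (s-r)(c - 2a - 2\log 2).
\]
So \eqref{twoset} yields $\nu(U') \le \exp(\frac32 a + \frac32 \log 2 - \frac c4) \le e^{-b}$.
\end{proof}

We now introduce cut-off functions. Let $\rho(t,x) := d_t(o,x)$ and fix a bounded time interval. By~\cite[Proposition~2]{KP}, $\cL\rho$ is bounded above on $\{\rho \ge 1\}$ away from the cut locus. The same bound holds in the sense of upper barriers, by the second variation argument of~\cite[Lemma~8.3]{perelman}. It also holds in the sense of distributions, because $\rho$ is locally Lipschitz and is locally semiconcave in $x \neq o$.

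Choose a smooth non-increasing function $\eta$ with $\eta = 1$ on $[0,1]$ and $\eta = 0$ on $[2,\infty)$. For $R \ge 1$ put $\zeta_R := \eta(\rho/R)^2$. This function has compact support over the time interval, and
\begin{equation}\label{cutoff}
\cL \zeta_R \ge -K/R, \qquad |\nabla \zeta_R|^2 \le K \zeta_R / R .
\end{equation}
Here $K$ depends on the flow and on the interval, but not on $R$. It will not enter any final estimate.

\begin{lemma}\label{maximum}
Let $\Psi$ be smooth on $[t,s] \times M$, and suppose that $\cL\Psi \ge c\Psi^2$ wherever $\Psi>0$, for some $c>0$. Then $\Psi(r,\cdot) \le 1/(c(s-r))$. If $\Psi(s,\cdot) \le 0$, then $\Psi \le 0$.
\end{lemma}

\begin{proof}
Put $w := \Psi - 1/(c(s-r))$ for the first claim and $w := \Psi$ for the second. In both cases $\cL w \ge cw^2$ wherever $w>0$.

If $\zeta_R w$ is positive somewhere, it attains its maximum at a time $r<s$. At that point, replacing $\rho$ by an upper barrier if necessary, we have $\nabla w = -w\nabla\zeta_R/\zeta_R$ and
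\[
0 \ge \cL(\zeta_R w) \ge c\,\zeta_R w^2 - 2Kw/R .
\]
Thus $\zeta_R w \le 2K/(cR)$ everywhere. Let $R \to \infty$.
\end{proof}

For the rest of this section we assume \eqref{mueller}. Taking $v=0$ gives $\cL(-S) \ge S^2/n$. Lemma~\ref{maximum} with $s \to \infty$ then shows that
\begin{equation}\label{positive}
S \ge 0 .
\end{equation}
It follows that, for $r<s$ and every Borel set $A$,
\begin{equation}\label{volume}
\int \nu_{y,r;s}(A) \, \vol_r(dy) \le \vol_s(A).
\end{equation}
Indeed, let $u \ge 0$ solve $\cL u = 0$ on a smooth relatively compact domain, with zero boundary values. Then $\frac{d}{dr}\int u \, d\!\vol_r = \frac12 \int (Su - \Delta u) \, d\!\vol_r \ge 0$. Exhausting $M$ gives \eqref{volume}.

\begin{proposition}\label{fisher}
Let $t<s$ and $p = p(x,t;\cdot,s)$. Then
\[
\int \big( |\nabla \log p|^2 + S \big) \, d\nu_{x,t;s} \le \frac{n}{s-t}.
\]
\end{proposition}

\begin{proof}
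Let $\omega(s)$ be a smooth compactly supported $1$-form. We solve
\[
\partial_r \omega + \tfrac12\big(\Delta\omega - \Ric(\omega)\big) = 0 \qquad \text{on } [t,s] \times M,
\]
where $\Delta$ is the connection Laplacian. Any solution satisfies
\begin{align*}
\cL |\omega|^2 &= |\nabla\omega|^2 + (\Ric-\cS)(\omega,\omega),\\
\cL \dv\omega &= -\langle \cS, \nabla\omega\rangle - (\dv\cS - \tfrac12 dS)(\omega).
\end{align*}
By the first identity, the solutions of the Dirichlet problems on an exhaustion of $M$ are bounded by $\sup|\omega(s)|$. Interior estimates then give a smooth solution on $[t,s]\times M$ with the same bound.

Put $\tau = r-t$ and $B = \tau\cS - g$. For $\varepsilon \in (0,1]$ define
\[
\Psi := |\omega|^2 + 2\tau \dv\omega + (1+\varepsilon)(n\tau - \tau^2 S).
\]
For $\tau>0$ the two identities above give
\begin{align*}
\cL\Psi &= |\nabla\omega - B|^2 + \varepsilon |B|^2 + \tau^2 \cD(-\omega/\tau) + \varepsilon\tau^2 \cD(0)\\
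&\ge \frac{\varepsilon}{1+\varepsilon} |\nabla\omega|^2 .
\end{align*}
By \eqref{positive} there is a constant $A$ such that $\Psi(s,\cdot) \le A$ and $\Psi - A \le 2(s-t)\sqrt n\,|\nabla\omega|$ on $[t,s] \times M$. Lemma~\ref{maximum} applies to $\Psi - A$ and shows that $\Psi \le A$.

So $\Psi(r,X_r)$ is a local submartingale that is bounded above, and $X$ does not explode. Therefore
\[
\int \Psi(s,\cdot)\, d\nu_{x,t;s} \ge \Psi(t,x) = |\omega(t,x)|^2 \ge 0 .
\]
In particular $S$ is $\nu_{x,t;s}$-integrable. Write $\omega(s) = (s-t)\xi$, let $\varepsilon \to 0$ and integrate by parts. We obtain
\[
\int \big( S + 2\langle \xi, \nabla\log p\rangle - |\xi|^2 \big)\, d\nu_{x,t;s} \le \frac{n}{s-t}
\]
for every smooth compactly supported $\xi$. Take the supremum over $\xi$.
\end{proof}

\begin{lemma}\label{entropy}
The entropy $h(x,t;s) := -\int \log p(x,t;\cdot,s) \, d\nu_{x,t;s}$ is finite, and the variance of $\log p(x,t;\cdot,s)$ under $\nu_{x,t;s}$ is at most $n$. For $t<s_1<s_2$,
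\begin{equation}\label{growth}
h(x,t;s_2) \le h(x,t;s_1) + \frac n2 \log\frac{s_2-t}{s_1-t}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta_N(a) := N\tanh(a/N)$. By \eqref{poincare}, \eqref{positive} and Proposition~\ref{fisher}, $\theta_N(\log p)$ has variance at most $n$. These functions converge pointwise to the finite function $\log p$, so their means stay bounded. Fatou's lemma gives the first two claims.

Put $\Phi(p) := p\,(N+\theta_N(\log p))$. Then
\[
0 \le \Phi \le 2Np, \qquad p\Phi' - \Phi \le p, \qquad p\Phi'' \le 1+1/N .
\]
As a function of its last time variable $r$, the density satisfies $\partial_r p = \frac12\Delta p - \frac12 Sp$, and $\partial_r \vol_r = \frac12 S \vol_r$. Hence, in the sense of distributions in $r$,
\begin{align*}
\frac{d}{dr}\int \zeta_R \Phi(p)\, d\!\vol_r
&= \int \Phi(p)\, \cL\zeta_R \, d\!\vol_r - \frac12 \int \zeta_R \big( \Phi'' |\nabla p|^2 + S(p\Phi'-\Phi) \big) d\!\vol_r\\
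&\ge -\frac{2NK}{R} - \Big(1+\frac1N\Big) \frac{n}{2(r-t)} .
\end{align*}
Integrate over $[s_1,s_2]$ and let $R \to \infty$. The contributions of the summand $Np$ cancel, because $p$ has total mass one at both times. Letting $N \to \infty$ proves \eqref{growth}.
\end{proof}

\begin{lemma}\label{small}
Let $t<s$, $\nu = \nu_{x,t;s}$ and $h = h(x,t;s)$.
\begin{enumerate}
\item[(i)] There is a Borel set $G$ with $\nu(G) \ge 3/4$ and $\vol_s(G) \le e^{h+2\sqrt n}$.
\item[(ii)] If $a \ge 0$ and $\nu(A) \ge e^{-a}$, then $\vol_s(A) \ge e^{h-6a-13n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{entropy} and Chebyshev's inequality, the set $G := \{|\log p + h| \le 2\sqrt n\}$ has $\nu(G) \ge 3/4$. This proves (i). Intersecting with $G$ also shows that every set of $\nu$-measure at least $1/2$ has volume at least $\frac14 e^{h-2\sqrt n}$.

For (ii), put $r = (t+s)/2$ and $A' := \{ y \mid \nu_{y,r;s}(A) \ge e^{-6a-9}\}$. Lemma~\ref{spread} with $b=1$ gives $\nu_{x,t;r}(A') \ge 1/2$. We apply the previous observation at time $r$, together with \eqref{volume} and \eqref{growth}:
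\[
e^{6a+9}\vol_s(A) \ge \vol_r(A') \ge \tfrac14 e^{h(x,t;r)-2\sqrt n} \ge \tfrac14\, 2^{-n/2} e^{h-2\sqrt n}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{weyl}]
Put $s = (1+\delta)t$ and $T = 4t/\delta$. Then
\[
s-t \le T-s, \qquad T-t \ge 3t/\delta, \qquad (T-t)/(s-t) \le 4/\delta^2 .
\]
Below, $c_1,c_2,\dots$ are universal constants. We will show that $P_{t,s}$ is close in norm to an operator with a small Hilbert--Schmidt norm.

\emph{Step 1: localisation at time $t$.}
By Lemma~\ref{variance} there is a point $z$ for which the closed $g(t)$-ball $B_0$ of radius $\sqrt{6nt}$ about $z$ has $\nu_t(B_0) \ge 1/2$. Let $B_1$ be the concentric ball of radius $15\sqrt{nt/\delta}$. By \eqref{twoset}, $\nu_t(M \setminus B_1) \le 2e^{-36n/\delta}$. H\"older's inequality and \eqref{hyper} give
\begin{equation}\label{tail}
\int_{M \setminus B_1} (P_{t,s}\varphi)^2 \, d\nu_t \le \nu_t(M \setminus B_1)^{\delta/(2+\delta)} \|\varphi\|^2_{L^2(\nu_s)} \le 2e^{-12n}\|\varphi\|^2_{L^2(\nu_s)} .
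\end{equation}

\emph{Step 2: comparison at time $T$.}
By \eqref{harnack}, for all $x,x' \in B_1$ and all Borel sets $A$,
\begin{equation}\label{compare}
\nu_{x,t;T}(A) \ge e^{-300n}\, \nu_{x',t;T}(A)^2 .
\end{equation}
Put $h_* := h(o,0;T)$, and let $G$ be the set given by Lemma~\ref{small}(i) for $\nu_T$. We have $\int \nu_{x',t;T}(G)\,\nu_t(dx') \ge 3/4$ and $\nu_t(B_0) \ge 1/2$. So some $x' \in B_0$ satisfies $\nu_{x',t;T}(G) \ge 1/4$. By \eqref{compare},
\begin{equation}\label{reach}
\nu_{x,t;T}(G) \ge e^{-c_1 n} \qquad \text{for all } x \in B_1 .
\end{equation}

Conversely, let $x \in B_1$, and let $G_x$ be the set given by Lemma~\ref{small}(i) for $\nu_{x,t;T}$. Exchange $x$ and $x'$ in \eqref{compare} and integrate over $x' \in B_0$. This gives $\nu_T(G_x) \ge e^{-c_2 n}$. Lemma~\ref{small}(ii), applied to $\nu_T$, then shows that $h(x,t;T) \ge h_* - c_3 n$. With \eqref{growth} we conclude that
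\begin{equation}\label{lower}
h(x,t;s) \ge h_* - c_4 n + n\log\delta \qquad \text{for all } x \in B_1 .
\end{equation}

\emph{Step 3: truncation of the kernel.}
Let
\[
W := \{ y \mid \nu_{y,s;T}(G) \ge e^{-(6c_1 n + 40n + 5)} \}.
\]
By \eqref{reach} and Lemma~\ref{spread}, $\nu_{x,t;s}(M \setminus W) \le e^{-10n}$ for all $x \in B_1$. By \eqref{volume},
\begin{equation}\label{volW}
\vol_s(W) \le e^{h_* + c_5 n}.
\end{equation}
Put $\Gamma := \delta^{-n} e^{-h_* + (c_4+74)n}$ and $A_x := \{ y \mid p(x,t;y,s) > \Gamma\}$. Then $\vol_s(A_x) \le 1/\Gamma$. By \eqref{lower} and Lemma~\ref{small}(ii), this forces $\nu_{x,t;s}(A_x) < e^{-10n}$ for all $x \in B_1$.

Define $Q \colon L^2(\nu_s) \to L^2(\nu_t)$ by
\[
Q\varphi(x) := 1_{B_1}(x) \int_{W \setminus A_x} \varphi \, d\nu_{x,t;s}.
\]
For $x \in B_1$ the Cauchy--Schwarz inequality gives
\[
|P_{t,s}\varphi(x) - Q\varphi(x)|^2 \le 2e^{-10n} P_{t,s}(\varphi^2)(x).
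\]
Together with \eqref{tail} this shows that $\|P_{t,s} - Q\| \le \sqrt2\,(e^{-5n}+e^{-6n}) \le \frac12 e^{-n}$.

\emph{Step 4: the Hilbert--Schmidt norm.}
We have $\int p(x,t;y,s)\,\nu_t(dx) = p(o,0;y,s)$. Using this and \eqref{volW},
\begin{align*}
\|Q\|_{\HS}^2 &= \int_{B_1} \int_{W \setminus A_x} \frac{p(x,t;y,s)^2}{p(o,0;y,s)} \vol_s(dy)\,\nu_t(dx)\\
&\le \Gamma \vol_s(W) \le e^{c_6 n}\delta^{-n}.
\end{align*}
Note that the unknown entropy $h_*$ has cancelled. Finally,
\[
\sigma_j(P_{t,s}) \le \|P_{t,s}-Q\| + j^{-1/2}\|Q\|_{\HS},
\]
which is at most $e^{-n}$ once $j \ge 4e^{(c_6+2)n}\delta^{-n}$.
\end{proof}

\section{Proof of Theorem~\ref{main}: Counting space-time harmonic functions}\label{counting}

The next three statements use only \eqref{super}.

\begin{lemma}\label{martingale}
If $u \in \cH_k$ and $0<t<s$, then $u(t,\cdot) = P_{t,s}u(s,\cdot)$ in $L^2(\nu_t)$.
\end{lemma}

\begin{proof}
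We use the It\^o formula for the radial process~\cite[Theorem~2]{KP}. It states that $\rho(r,X_r)$ is the sum of the usual martingale and drift terms and a non-increasing process carried by the cut locus. As $\eta$ is non-increasing, that process contributes with a nonnegative sign to $\zeta_R(r,X_r)$. By \eqref{cutoff}, with all functions evaluated at $(r,X_r)$,
\begin{align*}
E\big[u(s,X_s)^2\big] &\ge E\int_0^s \Big( \zeta_R|\nabla u|^2 + 2u\langle\nabla\zeta_R,\nabla u\rangle - \frac KR u^2 \Big) dr\\
&\ge E\int_0^s \Big( \frac12\zeta_R|\nabla u|^2 - \frac{3K}{R}u^2 \Big) dr .
\end{align*}
Letting $R \to \infty$ gives $E\int_0^s |\nabla u|^2 dr < \infty$. So the local martingale $u(r,X_r)$ is a square-integrable martingale, and the Markov property completes the proof.
\end{proof}

\begin{lemma}\label{det}
Let $\Lambda>1$ and $\theta>0$. Suppose that $\prod_{j=1}^m \sigma_j(P_{t,\Lambda t})^2 \le \theta^m$ for all $t>0$. If $\dim\cH_k \ge m$, then $\theta\Lambda^k \ge 1$.
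\end{lemma}

\begin{proof}
Let $u_1,\dots,u_m \in \cH_k$ be linearly independent, and let $J(t)$ be their Gram matrix in $L^2(\nu_t)$. By Lemma~\ref{martingale}, $J$ is non-decreasing in $t$. Each $\nu_t$ has full support, so $J(t_0)$ is positive definite for some $t_0$.

Lemma~\ref{martingale} and the min-max principle give $\det J(t) \le \theta^m \det J(\Lambda t)$ for $t \ge t_0$. Hence
\[
\det J(\Lambda^i t_0) \ge \theta^{-mi}\det J(t_0).
\]
On the other hand $\det J(t) = O(t^{mk})$. Let $i \to \infty$.
\end{proof}

\begin{proposition}\label{hs}
For $\Lambda>3$ and $t>0$ we have $\|P_{t,\Lambda t}\|_{\HS}^2 \le \exp\big(3n/(\Lambda-3)\big)$. Consequently, for every $k>0$,
\begin{equation}\label{exponential}
\dim\cH_k \le \big(3e\,(1+n/k)\big)^k .
\end{equation}
\end{proposition}

\begin{proof}
Put $s = \Lambda t$, $\tau = s-t$ and $\psi(x) := \big(\int d_t(x,y)^2\,\nu_t(dy)\big)^{1/2}$. The function $\psi$ is $1$-Lipschitz, and $\int\psi^2 d\nu_t \le 3nt$ by Lemma~\ref{variance}.

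Multiply \eqref{harnack} by $e^{-d_t(x,y)^2/\tau}$, integrate over $y$ with respect to $\nu_t$, and apply Jensen's inequality. This gives
\[
(P_{t,s}\varphi(x))^2 \le e^{\psi(x)^2/\tau}\,\|\varphi\|^2_{L^2(\nu_s)} .
\]
Therefore $\|P_{t,s}\|_{\HS}^2 \le \int e^{\psi^2/\tau} d\nu_t$. The first claim now follows from \eqref{square} for the measure $\nu_t$.

Take $\Lambda = 3+3n/k$. By the inequality of arithmetic and geometric means, Lemma~\ref{det} applies for every $m$ with $\theta = e^k/m$. So $\dim\cH_k \ge m$ implies $m \le (e\Lambda)^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $C$ be an integer with $C \ge \max\{13, 8C_0\}$. We use the inequality $\binom{a}{b} \ge (a/b)^b$.

Suppose first that $k \ge n/2$. Put $\delta = n/(2k)$ and $m = 2\lceil (C_0/\delta)^n\rceil$. By Theorem~\ref{weyl}, at least half of the first $m$ singular values of $P_{t,(1+\delta)t}$ are at most $e^{-n}$. All of them are at most $1$. So Lemma~\ref{det} applies with $\Lambda = 1+\delta$ and $\theta = e^{-n}$. Since $\theta\Lambda^k \le e^{-n/2} < 1$, we obtain
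\[
\dim\cH_k < m \le \Big(\frac{8C_0k}{n}\Big)^n \le \binom{n+Ck}{n}.
\]

Suppose now that $k<n/2$. Then $2k \le n \le (n+Ck)-2k$, and \eqref{exponential} gives
\[
\dim\cH_k \le \Big(\frac{13n}{k}\Big)^k \le \Big(\frac{n+Ck}{2k}\Big)^{2k} \le \binom{n+Ck}{2k} \le \binom{n+Ck}{n}. \qedhere
\]
\end{proof}

\section{Generalization to super Ricci flow, and Ricci solitons}\label{general}

Under the hypothesis \eqref{super} alone, finite dimensionality survives but the polynomial bound does not.

\begin{theorem}\label{superthm}
For every complete backwards super Ricci flow and every $k>0$,
\[
\dim\cH_k \le \big(3e(1+n/k)\big)^k .
\]
For every $n \ge 2$ there is such a flow with $\dim\cH_k \ge e^{c\sqrt k}$ for some $c>0$ and all large $k$.
\end{theorem}

We do not know the true rate between $e^{c\sqrt k}$ and $e^{Ck}$. The upper bound is Proposition~\ref{hs}. The example comes from the following construction.

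Let $(M,g_0)$ be complete, and let $f$ be a smooth function with complete gradient field such that $\Ric + \nabla^2 f \ge g_0$. Put $\Delta_f = \Delta - \nabla f\cdot\nabla$. Let $\phi_t$ be the flow of $-\nabla f/(2(1+t))$ with $\phi_0 = \mathrm{id}$, and set $g(t) := (1+t)\phi_t^*g_0$. Then
\[
\cS = \phi_t^*(g_0-\nabla^2 f) \le \Ric_{g(t)},
\]
with equality if $\Ric+\nabla^2f = g_0$. The operator $-\Delta_f$ has discrete spectrum in $L^2(\mu)$, where $\mu$ is the probability measure proportional to $e^{-f}\vol_0$~\cite{HN,chengzhou}.

\begin{lemma}\label{eigen}
For this flow, $\dim\cH_k$ is at least the number of eigenvalues of $-\Delta_f$ in $[0,k]$, counted with multiplicity.
\end{lemma}

\begin{proof}
The process $\phi_t(X_t)$ is the $\Delta_f$-diffusion at time $a = \frac12\log(1+t)$. If $\psi \in L^2(\mu)$ and $\Delta_f\psi = -\lambda\psi$, then $u(t,x) := (1+t)^{\lambda/2}\psi(\phi_t(x))$ solves $\cL u = 0$. It remains to bound $e^{a\Delta_f}(\psi^2)(o)$ uniformly in $a \ge 0$.

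Let $q_a$ be the heat kernel of $\Delta_f$ with respect to $\mu$. By the Bakry--\'Emery theorem the semigroup is hypercontractive~\cite{BGL}, so $\psi \in L^4(\mu)$. Since $\psi = e^\lambda e^{\Delta_f}\psi$, the Cauchy--Schwarz inequality gives
\[
e^{a\Delta_f}(\psi^2)(o) \le e^{2\lambda} e^{(a+1)\Delta_f}(\psi^2)(o) \le e^{2\lambda}\|\psi\|_{L^4(\mu)}^2\, q_{2a+2}(o,o)^{1/2}.
\]
The last factor is non-increasing in $a$. Hence $u \in \cH_\lambda$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{superthm}]
Take hyperbolic space with $f = \frac n2 d(o,\cdot)^2$. Then $\nabla^2f \ge ng_0$, so $\Ric+\nabla^2f \ge g_0$. For large $r$, the ball of radius $r$ about $o$ contains at least $c'e^{(n-1)r}$ disjoint unit balls.

Let $\chi_i$ be copies of a fixed bump function supported in these balls. The functions $e^{f/2}\chi_i$ have disjoint supports, and their Rayleigh quotients in $L^2(\mu)$ are at most $c''r^2$. Choose $r = \sqrt{k/c''}$, and apply the min-max principle and Lemma~\ref{eigen}.
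\end{proof}

We finish with two applications of Theorem~\ref{main} to complete gradient Ricci solitons. On these the field $\nabla f$ is always complete~\cite{zhang}.

\begin{corollary}
Let $\Ric+\nabla^2f = g_0$ on a complete $n$-dimensional manifold. Let $\lambda_j$ be the eigenvalues of $-\Delta_f$, and let $\lambda_j^{G}$ be those of the Gaussian soliton $(\R^n,|x|^2/2)$. Then $\lambda_j \ge \lambda_j^G/(2C)$ for all $j$, with the universal constant $C$ of Theorem~\ref{main}.
\end{corollary}

\begin{proof}
The first eigenvalue is $0$ in both cases. For $j \ge 2$ we have $\lambda_j \ge 1$ by the Bakry--\'Emery theorem, so $k := \lceil\lambda_j\rceil \le 2\lambda_j$. Lemma~\ref{eigen} and Theorem~\ref{main} give $j \le \binom{n+Ck}{n}$. This means that $\lambda_j^G \le Ck$.
\end{proof}

The next statement was known for weighted manifolds with $\Ric+\nabla^2 f \ge 0$ and bounded $f$~\cite{MW}. On a steady soliton $f$ typically grows linearly.

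\begin{corollary}
Let $\Ric+\nabla^2f = 0$ on a complete $n$-dimensional manifold, and let $k \ge 1$ be an integer. The solutions of $\Delta_f\psi = 0$ with $\psi = O\big((1+d(o,\cdot))^k\big)$ form a space of dimension at most $\binom{n+2Ck}{n}$.
\end{corollary}

\begin{proof}
Let $\phi_t$ be the flow of $-\nabla f/2$. Then $g(t) = \phi_t^*g_0$ is a backwards Ricci flow, and $Y_t = \phi_t(X_t)$ has generator $\frac12\Delta_f$. By the weighted Laplacian comparison theorem~\cite{WW}, $\Delta_f\, d(o,\cdot)$ is bounded above outside the unit ball. The It\^o formula for the radial process therefore gives $E[d(o,Y_t)^{2k}] = O((1+t)^{2k})$. Hence $\psi\circ\phi_t$ belongs to $\cH_{2k}$, and Theorem~\ref{main} applies.
\end{proof}

\end{document}
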